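\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\HB}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\SW}{\lambda_{SW}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Jac}{Jac}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Conical integrable systems and Hitchin systems]{Conical integrable systems, algebraic Darboux coordinates and Hitchin systems}
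\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every conical algebraically completely integrable system, with at worst symplectic singularities, is a linear subsystem of a parabolic Hitchin system on the projective line. In particular, its projective special geometry and its Frobenius manifolds are computed by spectral curves. The main step is an algebraic Darboux theorem for symplectic varieties with a contracting $\C^*$-action.
\end{abstract}

\maketitle

\section*{Introduction}

The base of an algebraically completely integrable system carries a special K\"ahler structure \cite{DM,Fr}. Call the system \emph{conical} if a $\C^*$-action contracts the base and rescales the symplectic form. The main examples are Hitchin systems \cite{Hi1}. Hertling, Hoevenaars and Posthuma \cite{HHP} showed that their Seiberg--Witten differential makes the special geometry projective, and used this to attach Frobenius manifolds to them.

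Conical systems in general serve as the Coulomb branch geometries of four-dimensional $N=2$ superconformal field theories. Hitchin systems account for the theories of class $\mathcal S$ \cite{Ga}. A general conical system, however, is defined without reference to any curve. Some are usually presented by varieties of higher dimension (cf.\ \cite{XY}), and their classification is a well-known problem already in rank two \cite{AM}. So it is natural to ask how far the converse of \cite{HHP} holds.

We show that Hitchin systems are universal. Every conical system has a family of spectral curves in $T^*\P^1$, whose coefficients are regular functions on the base, such that the tautological form $p\,dq$ is its Seiberg--Witten differential. The base is mapped finitely onto a subvariety of a Hitchin base which is defined, inside an equisingular stratum, by rational linear equations in the periods. Up to isogeny the phase space is generically a symplectic subvariety of the space of Higgs bundles. There is no restriction on the rank, the weights or the polarization type. For systems defined over $\overline\Q$, three punctures on $\P^1$ suffice.

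Any family of abelian varieties is an isogeny factor of a family of Jacobians. The point here is that the Liouville form becomes $p\,dq$ for a single pair of functions $p,q$. The level sets of $q$ then give algebraic Lagrangian subvarieties which dominate the base, and these have to be found. We prove that on any symplectic variety with a contracting $\C^*$-action the Liouville form equals $\sum p_i\,dq_i$ for suitable \emph{algebraic} functions. In particular, every conical symplectic singularity is generically covered by Lagrangian cones.

For smooth varieties this Darboux theorem can be read off from the cells of Bia{\l}ynicki-Birula \cite{BB}. When the phase space contains a cotangent bundle $T^*M$, the resulting covers of $M$ are familiar from \cite{DP}. The difficulty lies in the singular case. On a Fano contact manifold, Kebekus \cite{Ke} obtained Legendrian subvarieties from lines, but Kwon \cite{Kw} showed that lines do not suffice even on nilpotent orbit closures. For $\mathfrak{gl}_n$, Darboux coordinates in a finite extension of the function field were constructed by Kostant and Wallach \cite{KW}. We use curves of large degree instead of lines. Their existence rests on a theorem of Jovinelly, Lehmann and Riedl \cite{JLR}. The idea that twisted maps from a curve to a symplectic variety yield Lagrangians is due to Gaiotto, see \cite{Hi2,GR} and the residue argument in \cite{Li}. What we add is a boundary condition on jets which makes these Lagrangians exact and makes them cover the variety.

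\section*{Outline}
Section \ref{s1} fixes the terminology, and section \ref{s2} states the two theorems. Section \ref{s3} constructs Lagrangian subvarieties of a symplectic cone, and section \ref{s4} deduces the Darboux theorem. The spectral curves are constructed in section \ref{s5} and the Higgs bundles in section \ref{s6}. Section \ref{s7} draws the consequences for the Frobenius manifolds of \cite{HHP}.

\section{Some definitions}\label{s1}

\subsection{Conical integrable systems}
Varieties are irreducible, quasi-projective and defined over $\C$. A \emph{cone} is the spectrum of a normal, finitely generated, nonnegatively graded domain with degree zero part $\C$. A \emph{symplectic variety} is a normal variety $X$ with a symplectic form $\omega$ on $X_\reg$ which extends regularly to a resolution. It has canonical singularities \cite{Be}, and $\OO_X$ has a Poisson bracket.

Suppose that $\C^*$ acts with $t^*\omega=t^w\omega$ for some $w>0$. Let $\eps$ be $1/w$ times the generating vector field. The \emph{Liouville form} $\alpha=\iota_\eps\omega$ satisfies $d\alpha=\omega$. A \emph{Lagrangian cone} is a closed subvariety of dimension $\frac12\dim X$ which meets $X_\reg$ and on which $\alpha$ vanishes generically. It is Lagrangian and $\C^*$-invariant.

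\begin{definition}\label{def}
A \emph{conical integrable system} of rank $r\ge1$ is a $\C^*$-equivariant projective surjection $\pi:X\to B$, where $X$ is a symplectic variety of dimension $2r$ with $\omega$ of weight $w>0$, and $B$ is a cone. Over a dense open set $B^\circ\subset B_\reg$ the map $\pi$ is required to be smooth, with Lagrangian abelian varieties as fibers.
\end{definition}

On $B^\circ$ there is the variation of Hodge structures $V=R^1\pi_*\Q$ with Gauss--Manin connection $\nabla$. The forms $\lambda_b=\alpha|_{X_b}$ define a section $\lambda$ of $V^{1,0}$. If $\tilde v$ is a local lift of $v\in T_bB$, Cartan's formula gives $\nabla_v\lambda=(\iota_{\tilde v}\omega)|_{X_b}$. Hence
\begin{equation}\label{cy}
\nabla_\bullet\lambda:T_bB\to V_b^{1,0}\ \text{ is an isomorphism, and }\ \nabla_\eps\lambda=\lambda .
\end{equation}
Here $\eps$ also denotes the induced vector field on $B$.

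\begin{remark}
The hypothesis on $X$ only has to be checked in codimension one on $B$, cf.\ \cite{Sa}. Let $X\to B$ be as above, except that $X$ is smooth and the closed regular form $\omega$ may degenerate outside $\pi^{-1}(B^\circ)$. Suppose that every prime divisor of $B$ is the image of a prime divisor of $X$ which is not a component of $K_X=\operatorname{div}(\omega^r)$. Then $K_X$ is very exceptional over $B$, so a relative minimal model program contracts it \cite[Theorem 1.8]{Bi}. The program is equivariant and changes nothing over $B^\circ$. Its output is a conical integrable system.
\end{remark}

\subsection{Spectral families}
Let $q$ be the coordinate on $\P^1$ and let $D\subset\P^1$ be a finite set containing $\infty$. The \emph{Hitchin base} is
\[
\HB_{N,D}=\bigoplus_{j=1}^N H^0\bigl(\P^1,K^{\otimes j}((j-1)D)\bigr).
\]
A point $a=(a_j(q)\,dq^{\otimes j})_j$ defines the \emph{spectral curve}
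\begin{equation}\label{spec}
p^N+a_1(q)p^{N-1}+\dots+a_N(q)=0
\end{equation}
in $T^*(\P^1\setminus D)$, with \emph{Seiberg--Witten differential} $\SW=p\,dq$.

A morphism $a:S\to\HB_{N,D}$ from a smooth variety defines a \emph{spectral family} if the curves \eqref{spec} are reduced, their normalized completions form a smooth projective family $\Sigma\to S$, and the reduced preimage of $D$ in $\Sigma$ is \'etale over $S$. The fibers of $\Sigma$ may be disconnected. If the general curve is reduced, these conditions hold over a dense open subset of $S$. We therefore can and do partition the locus of reduced curves in $\HB_{N,D}$ into finitely many smooth \emph{strata}, each defining a spectral family.

We write $\partial_v$ for differentiation along $v\in TS$ at constant $q$. The next lemma is a version of \cite[\S8]{HHP} for singular curves, cf.\ also \cite{Hi3}.

\begin{lemma}\label{der}
In a spectral family, $p\,dq$ is a regular form on the total space $\Sigma$. The class $\nabla_v\SW$ is represented by the holomorphic differential $(\partial_vp)\,dq$. It vanishes if and only if $da(v)=0$.
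\end{lemma}
\begin{proof}
Regularity is clear away from $D$. Let $s$ be a local coordinate on $\P^1$ centered at a point of $D$, and write $p\,dq=f\,ds/s$. Then $f$ satisfies a monic equation whose other coefficients vanish at $s=0$. So $f$ is regular and vanishes on the reduced divisor $\{s=0\}$ of $\Sigma$, where $ds/s$ has a simple pole. This proves regularity. By Cartan's formula, $\nabla_v\SW$ is the restriction of $\iota_{\tilde v}(dp\wedge dq)$ to the fiber. This does not depend on the lift $\tilde v$ and equals $(\partial_vp)\,dq$. Finally, the simple roots of \eqref{spec} are all stationary if and only if the coefficients are.
\end{proof}

\subsection{Parabolic Higgs bundles}
Let $\mathcal F$ be a vector bundle on $\P^1$ with flags in the fibers over $D$. A \emph{strongly parabolic Higgs field} is a map $\Phi:\mathcal F\to\mathcal F\otimes K(D)$ whose residues send each step of the flags into the next smaller one. The characteristic polynomial of $\Phi$ lies in $\HB_{N,D}$, where $N$ is the rank. By Serre duality the pairs $(\mathcal F,\Phi)$ form the cotangent stack of the stack of flagged bundles. This is the \emph{parabolic Hitchin system}. In a family of such pairs, its Liouville form $\alpha_H$ is the trace pairing of $\Phi$ with the Kodaira--Spencer class of the flagged bundle.

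\section{Hitchin systems from conical integrable systems}\label{s2}

\begin{theorem}\label{main}
Let $\pi:X\to B$ be a conical integrable system. Then there are $N$, $D$ and a finite morphism
\[
a:B\to\HB_{N,D},\qquad a_j\text{ homogeneous of weight }jw,
\]
with the following properties. On a dense open set $U\subset B^\circ$, the map $a$ is an immersion into one stratum $\mathcal S$ and defines a spectral family $\Sigma\to U$. Moreover:
\begin{itemize}
\item[(a)] There is an embedding of variations of rational Hodge structures
\[
\iota:V_b\hookrightarrow H^1(\Sigma_b,\Q)\quad(b\in U)\qquad\text{with}\qquad\iota(\lambda)=\SW .
\]
\item[(b)] The image of $a$ is linear. That is, $a$ identifies the germ of $U$ at $b$ with the germ at $a(b)$ of the locus in $\mathcal S$ where $\int_c\SW=0$ for all rational cycles $c$ annihilated by $\iota(V_b)$.
\item[(c)] For some \'etale $U'\to U$, the family $X\times_BU'$ is an abelian scheme and has a homomorphism with finite kernel to the relative Jacobian of $\Sigma$. This defines a family of strongly parabolic Higgs bundles on $\P^1$, with characteristic polynomial $a$, along which $\alpha_H$ pulls back to a nonzero constant multiple of $\alpha$.
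\item[(d)] If the system is defined over $\overline\Q$, one can take $D=\{0,1,\infty\}$.
\end{itemize}
\end{theorem}

The proof occupies sections \ref{s5} and \ref{s6}. It depends on the following result, which does not involve an integrable system and is proved in sections \ref{s3} and \ref{s4}.

\begin{theorem}\label{darboux}
Let $X$ be a symplectic variety of dimension $2r$ with a $\C^*$-action for which $\omega$ has positive weight. Suppose that $\lim_{t\to0}t\cdot x$ exists for general $x\in X$. Then there are a variety $W$, an \'etale morphism $W\to X_\reg$ and functions $p_1,\dots,p_r,q_1,\dots,q_r$ on $W$ such that
\[
\alpha=p_1\,dq_1+\dots+p_r\,dq_r\qquad\text{on }W.
\]
\end{theorem}

\begin{remark}
(i) Since $d\alpha$ is nondegenerate, $(q,p):W\to T^*\C^r$ is \'etale. So $\C(X)$ and the standard Poisson field $\C(q,p)$ have a common finite extension.

(ii) Theorem \ref{main} does not say that $X$ is a whole Hitchin system. The curves \eqref{spec} may be singular or reducible, and we give no bound on $N$. The map $a$ need not be injective, since it is invariant under the $w$-th roots of unity.

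(iii) The base in (d) is the Coulomb branch of Gaiotto's theory $T_N$ \cite{Ga}.
\end{remark}

\section{Lagrangian subvarieties of a symplectic cone}\label{s3}

This section proves the following proposition.

\begin{proposition}\label{cone}
Let $Y$ be a cone of dimension $2n$ with klt singularities, and let $\omega$ be a symplectic form on $Y_\reg$ of weight $w>0$. Then a general point of $Y$ lies on a Lagrangian cone.
\end{proposition}

For $n=0$ there is nothing to prove, and for $n=1$ the orbit closures will do. So let $n\ge2$. After dividing $\C^*$ by a finite group we may assume that the action is effective.

\subsection{The quotient}
Let $P=\operatorname{Proj}\OO(Y)$, and let $Y^\circ\subset Y$ be the preimage of $P_\reg$. The following is standard, cf.\ \cite{Na}.

\begin{lemma}
$P$ is a klt Fano variety, and $Y^\circ\to P_\reg$ is a principal $\C^*$-bundle.
\end{lemma}
\begin{proof}
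Suppose that $\zeta\in\C^*$ fixes a divisor pointwise. Then $\zeta$ has finite order and fixes a hyperplane in the tangent space at a smooth point of $Y$. This hyperplane is not isotropic because $n\ge2$, so $\zeta^w=1$. Hence $\zeta$ acts on the tangent space with determinant one, thus trivially, and $\zeta=1$. So the action is free in codimension one.

Let $u$ be a homogeneous function of degree $k>0$. The map $\C^*\times\{u=1\}\to Y$ is \'etale, so the slice $\{u=1\}$ is klt. The corresponding chart of $P$ is the quotient of the slice by $\mu_k$, which acts freely in codimension one. Hence $P$ is klt. By purity of the branch locus the quotient map is \'etale over $P_\reg$, which gives the principal bundle. Finally, $\alpha\wedge\omega^{n-1}$ trivializes $K_P\otimes\OO(nw)$ on $P_\reg$, so $-K_P$ is ample.
\end{proof}

The tangent bundle of $Y^\circ$ descends to the Atiyah bundle $\EE$ on $P_\reg$:
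\begin{equation}\label{atiyah}
0\to\OO\to\EE\to T_P\to0 .
\end{equation}
The form $\omega$ is a perfect pairing on $\EE$ with values in $\OO(w)$.

\subsection{Positive curves}
We use the following consequence of \cite[Theorem 1.3]{JLR}:

\emph{For every klt Fano variety $P$ there are a smooth projective curve $\Gamma$ and a morphism $f:\Gamma\to P_\reg$ such that every quotient bundle of $f^*T_P$ of positive rank has positive degree.}

By \cite{Xu} one can even take $\Gamma=\P^1$, but we do not need this. Fix $\Gamma$ and let $g$ be its genus. The next proof applies to $\EE$ the reduction to positive characteristic which is used for $T_P$ in \cite{JLR} and goes back to Mori.

\begin{lemma}\label{pos}
For every integer $c\ge0$ there is a morphism $f:\Gamma\to P_\reg$ with $H^1(\Gamma,f^*\EE(-\Delta))=0$ for all effective divisors $\Delta$ of degree at most $c$.
\end{lemma}
\begin{proof}
Start with $f$ as in the quoted theorem. The pull-back of \eqref{atiyah} does not split, since a splitting would give a holomorphic connection on $f^*\OO(1)$, which has positive degree.

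Let $Q\neq0$ be a quotient bundle of $f^*\EE$, and let $I\subset Q$ be the image of $\OO$. Then $\deg I=0$, and $Q/I$ is a quotient sheaf of $f^*T_P$. It is nonzero, because otherwise $\OO\to Q$ would be an isomorphism and the sequence would split. So $\deg Q=\deg(Q/I)>0$. By Hartshorne's criterion \cite{Ha}, $f^*\EE$ is ample.

Spread everything out over a finitely generated ring $R\subset\C$, and reduce modulo a general maximal ideal. The reduction of $f^*\EE$ is ample. Hence there is $\delta>0$ such that, for every finite map $\psi$ to the reduced curve, each line bundle quotient of $\psi^*f^*\EE$ has degree at least $\delta\deg\psi$. Take for $\psi$ a power of the Frobenius endomorphism with $\delta\deg\psi>2g-2+c$. Then there is no nonzero map $\psi^*f^*\EE\to K_\Gamma(\Delta)$. By Serre duality $f\psi$ has the required vanishing property.

In particular $H^1((f\psi)^*T_P)=0$. So the scheme $\operatorname{Hom}_R(\Gamma,P_\reg)$ is smooth over $R$ at $f\psi$ \cite[II.1.7]{Ko}. The vanishing property is open, because the divisors $\Delta$ form a proper family. It therefore holds at a point of the generic fiber, and so for a morphism defined over $\C$.
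\end{proof}

\subsection{The residue theorem}
We now prove proposition \ref{cone}. Take $f$ as in lemma \ref{pos} with $c=2g+2$, and put $E=f^*\EE$ and $L=f^*\OO(w)$. Then $E\cong E^*\otimes L$, so $\deg E=n\deg L$.

\medskip
\emph{Step 1: a differential without zeros.}
For $\deg\Delta=c$ we have $\chi(E(-\Delta))\ge0$. This says that $e:=\deg(L\otimes K_\Gamma^{-1})\ge4g+4$. Choose points $s_0\ne s_1$ and put $m=e-1-4g\ge3$. The bundle $L\otimes K_\Gamma^{-1}(-s_0-ms_1)$ is the square of a line bundle of degree $2g$. The latter is base point free, so it has a section not vanishing at $s_0$. Thus
\[
L\otimes K_\Gamma^{-1}\cong\OO\Bigl(s_0+\sum_{i=1}^km_is_i\Bigr),\qquad m_i\ge2,\quad k\le2g+1,
\]
with distinct points $s_0,\dots,s_k$. Let $\beta$ be a rational section of $K_\Gamma\otimes L^{-1}$ with divisor $-s_0-\sum m_is_i$. Put $\Delta=s_1+\dots+s_k$. Then
\begin{equation}\label{van}
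H^1(E(-\Delta))=H^1(E(-\Delta-s_0))=0 .
\end{equation}

\emph{Step 2: a space of sections.}
Let $\mathcal Y\to\Gamma$ be the bundle with fiber $Y^\circ$ associated with the principal bundle $f^*Y^\circ$. It has a tautological section $y_0$ with normal bundle $E$. The forms $\alpha$ and $\omega$ are relative forms on $\mathcal Y$ with values in $L$.

Consider the scheme of sections $y$ with $y(s_i)=y_0(s_i)$ for $1\le i\le k$. By \eqref{van} it is smooth at $y_0$, with tangent space $H^0(E(-\Delta))$. Let $T$ be a smooth irreducible affine neighborhood of $y_0$ in it. By Riemann--Roch,
\begin{equation}\label{dimT}
\dim T=n+\mu,\qquad\text{where }\ \mu=n\sum_{i=1}^k(m_i-2).
\end{equation}

Trivialize the principal bundle near $s_0,\dots,s_k$. Near these points, sections become maps to $Y^\circ$ and $\beta$ becomes an ordinary differential. Normalize $\Res_{s_0}\beta=1$. Evaluation at $s_0$ is a map $\ev:T\to Y^\circ$. By \eqref{van} it is a submersion at $y_0$, with kernel $I=H^0(E(-\Delta-s_0))$.

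For a tangent vector $\delta$ to $T$, the contraction $\alpha(\delta)$ is a global section of $L$. The residue theorem gives
\begin{equation}\label{res}
(\ev^*\alpha)(\delta)=-\sum_{i=1}^k\Res_{s_i}\beta\,\alpha(\delta).
\end{equation}

\emph{Step 3: the residues.}
Fix $i\ge1$ and a local parameter $s$ at $s_i$. By the formal Darboux theorem, the formal neighborhood of $y_0(s_i)$ in $Y^\circ$ is that of the origin in a symplectic vector space $(\mathfrak v,\omega_0)$. There $\alpha=\frac12\omega_0(x,dx)+d\phi$ for a formal function $\phi$. A section $y\in T$ has a Taylor series $x(s)\in s\,\mathfrak v[[s]]$, and each coefficient is a regular function on $T$.

Since $\beta$ has a pole of order exactly $m_i$, the formula $\Omega_i(x,x')=\Res\beta\,\omega_0(x,x')$ defines a symplectic form on
\[
J_i=s\,\mathfrak v[[s]]\big/s^{m_i-1}\mathfrak v[[s]],\qquad\dim J_i=2n(m_i-2).
\]
Let $j_i:T\to J_i$ be the truncated Taylor series. The $i$-th residue in \eqref{res} is the value on $\delta$ of the form
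\[
\tfrac12\Omega_i(j_i,dj_i)+d\bigl(\Res\beta\,\phi(x(s))\bigr).
\]
The function in brackets involves only finitely many coefficients of $x(s)$, so it is regular on $T$.

Let $j:T\to J=\bigoplus J_i$ be the product map; note that $\dim J=2\mu$. We have shown that for any linear Darboux coordinates $(\xi_l,\eta_l)$ on $J$ there is a regular function $h$ on $T$ with
\begin{equation}\label{key}
\ev^*\alpha=-\sum_{l=1}^\mu\eta_l\,d\xi_l+dh .
\end{equation}

\emph{Step 4: exact Lagrangians.}
At $y_0$, the kernel of $dj$ on $I$ is
\[
H^0\Bigl(E\bigl(-s_0-\textstyle\sum(m_i-1)s_i\bigr)\Bigr)=H^0(E^*\otimes K_\Gamma(\Delta))=H^1(E(-\Delta))^*=0 .
\]
Differentiating \eqref{key} shows that $dj(I)$ is isotropic in $J$. Choose the Darboux coordinates so that the Lagrangian subspace $\{\xi=0\}$ meets $dj(I)$ only in $0$. Then $(\ev,\xi):T\to Y^\circ\times\C^\mu$ is an immersion at $y_0$. Shrink $T$ so that it is an immersion everywhere.

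By \eqref{key}, $d\ev$ maps $\ker d\xi$ injectively onto an isotropic subspace, so $\ker d\xi$ has dimension at most $n$. By \eqref{dimT} it has dimension at least $n$. So $\xi$ is a submersion. Its fibers are immersed in $Y^\circ$ as Lagrangians, and $\alpha=dh$ on them.

\medskip
\emph{Step 5: cones.}
If $dh$ vanishes on $\ker d\xi$ identically, the fibers of $\xi$ give Lagrangian cones. Otherwise $(\xi,h)$ is a submersion at a general point $y\in T$. Its fiber $H$ through $y$ has dimension $n-1$, and $\alpha$ vanishes on $H$. The vector $\eps$ does not lie in the Lagrangian space $d\ev(\ker d\xi)$ at $y$, since $\iota_\eps\omega=\alpha$ does not vanish on that space. So $\C^*\cdot\ev(H)$ has dimension $n$ at $\ev(y)$. The form $\alpha$ vanishes on it, because $\alpha$ is homogeneous and $\alpha(\eps)=0$.

In both cases $\ev(y)$ lies on a Lagrangian cone for general $y$. Since $\ev$ is dominant, proposition \ref{cone} follows. \qed

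\section{Darboux coordinates}\label{s4}

Let $X$ be as in theorem \ref{darboux}. We first reduce to cones, and then put the Lagrangian cones into a family.

\begin{lemma}\label{cover}
The union of the Lagrangian cones in $X$ is not contained in a countable union of proper closed subsets.
\end{lemma}
\begin{proof}
By Sumihiro's theorem \cite{Su}, $X$ is covered by finitely many invariant affine open sets. Such a set contains every point whose limit it contains. So in one of them, $\Spec R$, a dense set of points has a limit. Then $R=\bigoplus_{j\ge0}R_j$ is nonnegatively graded, and we replace $X$ by $\Spec R$. The fixed locus is $M=\Spec R_0$, and the limit map is the projection $\rho:X\to M$. We may shrink $M$ by inverting elements of $R_0$. So assume that $M$ is smooth, with \'etale coordinates $u_1,\dots,u_d$. The Poisson bracket has degree $-w$, hence $\{R_0,R_0\}=0$.

By \cite[Theorem 2.3]{Ka}, $X$ is a finite union of smooth locally closed Poisson subvarieties on which the Poisson structure is nondegenerate. One of them contains a dense open part of $M$. At a point $m$ of this part the $du_i$ are independent on the stratum, so the Hamiltonian vectors of the $u_i$ are independent. Hence there are homogeneous $v_1,\dots,v_d\in R$ with $\det\{u_i,v_j\}(m)\ne0$. Functions of positive degree vanish at $m$, so $v_j\in R_w$ and $\{u_i,v_j\}\in R_0$. After inverting the determinant and taking $R_0$-linear combinations, we have $\{u_i,v_j\}=\delta_{ij}$.

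The derivations $\{u_i,\cdot\}$ commute, and they are locally nilpotent because they have negative degree. By Taylor's formula $R=R'[v_1,\dots,v_d]$, where the graded ring $R'\supset R_0$ is their common kernel. Therefore
\[
\rho^{-1}(m)=Y_m\times\C^d ,
\]
where $Y_m$ is the fiber of $\Spec R'\to M$.

For general $m$, the fiber $\rho^{-1}(m)$ is normal with canonical singularities, and its smooth locus lies in $X_\reg$. It contracts to the point $m$, so $Y_m$ is a klt cone of dimension $2r-2d$. The kernel of $\omega$ on $\rho^{-1}(m)$ is spanned by the Hamiltonian fields of the $u_i$, which are the translations of $\C^d$. So the restriction of $\omega$ is pulled back from a symplectic form of weight $w$ on $(Y_m)_\reg$, and the same holds for the Liouville forms.

If $\Lambda\subset Y_m$ is a Lagrangian cone, then so is $\Lambda\times\C^d\subset X$. By proposition \ref{cone} these cover a dense open subset of $\rho^{-1}(m)$. Given countably many proper closed subsets of $X$, a very general fiber of $\rho$ lies in none of them. The lemma follows.
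\end{proof}

\begin{proof}[Proof of theorem \ref{darboux}]
Let $X$ and $\alpha$ be defined over a countable algebraically closed field $k\subset\C$. By lemma \ref{cover}, some Lagrangian cone contains a point $x$ which lies on no proper closed subset defined over $k$. This cone is defined over a finitely generated extension of $k$. So it is a member of an irreducible family $\Lambda\subset X\times M'$ of Lagrangian cones which is defined over $k$. The image of $\Lambda$ in $X$ contains $x$, so it is dense.

At a general point of $\Lambda$ both projections are submersions. The tangent space of $M'$ then surjects onto the $r$-dimensional normal space of the corresponding cone in $X$. Choose a smooth $r$-dimensional subvariety $M''\subset M'$ whose tangent space maps isomorphically onto it. Near the chosen point, the preimage $W$ of $M''$ in $\Lambda$ is \'etale over $X_\reg$ and smooth over $M''$. Let $q_1,\dots,q_r$ be \'etale coordinates on $M''$. Since $\alpha$ vanishes on the fibers of $W\to M''$, it is a linear combination of the $dq_i$.
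\end{proof}

\section{The Seiberg--Witten differential}\label{s5}

From now on $\pi:X\to B$ is a conical integrable system. The letter $U$ denotes a dense open subset of $B^\circ$, which is shrunk whenever necessary.

\subsection{Curves in the fibers}
\begin{definition}
A \emph{spectral datum} consists of a smooth projective family of curves $Z\to U$ with irreducible total space, a morphism $\gamma:Z\to X$ over $U$, and rational functions $p,q$ on $Z$, such that
\begin{itemize}
\item[(i)] $q$ is transcendental over $\C(B)$ and $\gamma^*\alpha=p\,dq$ on the total space $Z$;
\item[(ii)] $\gamma^*:V_b\to H^1(Z_b,\Q)$ is injective for $b\in U$.
\end{itemize}
\end{definition}

\begin{proposition}
Every conical integrable system has a spectral datum.
\end{proposition}
\begin{proof}
Since $\pi$ is proper and $B$ is a cone, all limits exist in $X$ and theorem \ref{darboux} applies. Choose a point $o\in W$ at which all $p_i$ are nonzero and which lies over a point $b\in B^\circ$ other than the vertex. We first make the level set of $q$ transversal to the fiber of $\pi$.

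Pass to an \'etale neighborhood of $o$ on which $x_i=\sqrt{2p_i}$ and $y_i=q_ix_i$ are defined. These are \'etale coordinates with
\[
\alpha=\tfrac12\sum(x_i\,dy_i-y_i\,dx_i).
\]
This formula is invariant under linear symplectic substitutions, and $\eps$ is half the radial vector field. As $b$ is not the vertex, $\eps(o)$ does not lie in the Lagrangian subspace $\ker d\pi$. So it lies in a complementary Lagrangian subspace $\mathfrak l$. After a symplectic substitution, $o$ has coordinates $x_i=1$, $y_i=0$, and $\mathfrak l=\{dy=0\}$. Redefine $q_i=y_i/x_i$ and $p_i=x_i^2/2$. Then again $\alpha=\sum p_i\,dq_i$, and now $(\pi,q)$ is \'etale at $o$.

The $(1,0)$-part of a nonzero class in $H^1(X_b,\Q)$ is a nowhere vanishing form on $X_b$. There are only countably many such classes. So there is a vector $v\in\ker d\pi$ at $o$ on which none of these forms vanishes. After a linear change of the $q_i$, and the dual change of the $p_i$, we have $dq_i(v)=0$ for $i\ge2$. Let $Z^0$ be the component of $\{q_2=\dots=q_r=0\}$ through $o$. On $Z^0$ we have $\alpha=p_1\,dq_1$, and $(\pi,q_1)$ is \'etale at $o$.

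Let $Z\to U$ be a smooth projective model of $Z^0$ over $B$. Since $\pi$ is proper, we may assume that $\gamma:Z\to X$ is a morphism. Condition (i) holds with $(p,q)=(p_1,q_1)$.

The kernel of $\gamma^*$ is a local subsystem of $V|_U$. It extends to $B^\circ$, because $\pi_1(U)\to\pi_1(B^\circ)$ is onto. Suppose that it has a nonzero rational flat section near $b$. The $(1,0)$-part of this section vanishes on the fibers of $Z^0$ over points of $U$. By continuity it vanishes on $v$, a contradiction. This proves (ii).
\end{proof}

\subsection{The spectral curves}\label{s5.2}
Fix a spectral datum. Define rational functions $a_j\in\C(B)(q)$ by requiring that \eqref{spec} is the minimal polynomial of $p$ over $\C(B)(q)$.

The form $p\,dq=\gamma^*\alpha$ is regular on the total space $Z$. On a prime divisor on which $q$ is nonconstant, $dq$ is generically nonzero, so $p$ has no pole there. Hence all poles of $p$ lie over a finite set $D\ni\infty$ of \emph{constant} values of $q$. Let $s$ be a local coordinate at a point of $D$, and write $p\,dq=f\,ds/s$. Regularity forces $f$ to vanish on every component of $\{s=0\}$. The elementary symmetric functions of the conjugates of $f$ then vanish at $s=0$. So $a_j\,dq^{\otimes j}$ has a pole of order at most $j-1$ there. We obtain a morphism $a:U\to\HB_{N,D}$.

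The curves \eqref{spec} are generically reduced. So we may assume that $a$ maps $U$ into one stratum $\mathcal S$, and that there is a finite surjection $\varphi:Z\to\Sigma$ onto the spectral family, with $\varphi^*\SW=\gamma^*\lambda$.

\begin{proof}[Proof of theorem \ref{main} (a) and (b)]
The map $\varphi^*$ is injective on rational cohomology, and its image $H$ is a local subsystem of the cohomology of the curves $Z_b$. The flat bundle $H\otimes\OO_U$ contains $\gamma^*\lambda$, hence also its derivatives. By \eqref{cy} it contains $\gamma^*V^{1,0}$. As $H$ is real, it contains $\gamma^*V$. So $\iota=(\varphi^*)^{-1}\gamma^*$ is well defined, and it is injective by (ii). This proves (a).

For $v\ne0$ we get $\nabla_v\SW=\iota(\nabla_v\lambda)\ne0$. By lemma \ref{der}, $a$ is an immersion. The same lemma and \eqref{cy} give $\partial_\eps p=p$. Hence $\eps(a_j)=ja_j$, which says that $a_j$ has weight $jw$.

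Let $\mathcal L\subset\mathcal S$ be the analytic germ in (b). It is the locus where $\SW$ lies in the flat extension of $\iota(V_b)\otimes\C$, so it contains the image of the germ $(U,b)$. By lemma \ref{der}, the map $v\mapsto\nabla_v\SW$ embeds the Zariski tangent space of $\mathcal L$ into $\iota(V_b^{1,0})$, which has dimension $r$. An analytic germ of embedding dimension at most $r$ which contains an $r$-dimensional manifold is equal to it. This proves (b).
\end{proof}

\subsection{Extension over the discriminant}
\begin{proposition}
The map $a$ extends to a finite morphism $B\to\HB_{N,D}$.
\end{proposition}
\begin{proof}
We compare the size of $a(b)$ with the Hodge norm of $\lambda_b$. Choose norms on the summands of $\HB_{N,D}$ and put $|a|=\max_j\|a_j\|^{1/j}$. For any $a\in\HB_{N,D}$ let
\[
\nu(a)=i\int_\C\sum|p|^2\,dq\wedge d\bar q,
\]
where the sum runs over the roots of \eqref{spec} with multiplicities. On the compact set $\{|a|=1\}$ the roots satisfy a uniform bound $|p\,dq|\le C|s|^{-1+1/N}|ds|$ near the points of $D$. By dominated convergence $\nu$ is continuous on this set, and it is positive. By homogeneity, the ratio $\nu(a)/|a|^2$ is bounded above and below by positive constants.

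For $b\in U$, the number $\nu(a(b))$ is the squared Hodge norm of $\lambda_b$ for the polarization induced by $\iota$. Any two polarizations of $V|_U$ differ by a flat endomorphism. It is self-adjoint and positive, with constant eigenvalues, so the two Hodge norms are uniformly equivalent. Let $\kappa$ be any K\"ahler form on $\pi^{-1}(U)$. We conclude that, up to factors bounded above and below on $U$,
\begin{equation}\label{norm}
|a(b)|^2\asymp\int_{X_b}i\,\alpha\wedge\bar\alpha\wedge\kappa^{r-1}.
\end{equation}
The volume $\int_{X_b}\kappa^r$ is constant. Fix a compact set $C\subset B$.

First let $\kappa$ be a K\"ahler form on an equivariant projective resolution of $X$ which is an isomorphism over $X_\reg$. Both $\omega$ and $\eps$ extend to the resolution, hence so does $\alpha$. Its length is bounded over $C$. By \eqref{norm}, $a$ is bounded on $C\cap U$. Since $B$ is normal, $a$ extends to a morphism.

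Next let $\kappa$ be the Fubini--Study form of an embedding of $X$ in a projective space. Let $u\in\OO(B)$ be homogeneous of degree $d>0$. Its Hamiltonian field $v_u$ is a derivation of $\OO_X$. It is therefore locally the restriction of a holomorphic vector field on the ambient space, and has bounded length over $C$. It is tangent to the fibers, and $\alpha(v_u)=\pm\eps(u)=\pm(d/w)u$. So the length of $\alpha|_{X_b}$ is everywhere at least a constant times $|u(b)|$. By \eqref{norm} we get $|u(b)|\le\mathrm{const}\cdot|a(b)|$ on $C\cap U$, and by continuity on the interior of $C$.

Thus $a^{-1}(0)$ is the vertex of $B$. An equivariant morphism of cones with this property is finite, by the graded Nakayama lemma.
\end{proof}

\subsection{Three punctures}
\begin{proof}[Proof of theorem \ref{main} (d)]
A spectral datum is defined over a finitely generated $\overline\Q$-algebra. Its defining properties persist under a general specialization, so there is one defined over $\overline\Q$. Its set $D$ consists of algebraic points. By Belyi's theorem \cite{Bel} there is a nonconstant map $\tau:\P^1\to\P^1$ which sends $D$ and all its own critical points into $\{0,1,\infty\}$. Replace $(p,q)$ by $(p/\tau'(q),\tau(q))$. This is again a spectral datum, and the poles of the new function $p$ lie over $\{0,1,\infty\}$. All other parts of the theorem are proved for an arbitrary spectral datum.
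\end{proof}

\section{The Higgs bundles}\label{s6}

It remains to prove theorem \ref{main} (c). For a general constant $c$, the divisor $\{q=c\}\subset Z$ is generically \'etale over $U$, and $\gamma^*\alpha$ vanishes on it. So over some \'etale $U'\to U$, the family $X'=X\times_BU'$ has a section $\sigma$ with $\sigma^*\alpha=0$. We use $\sigma$ as the origin of $X'$.

After a further \'etale base change, $\Sigma$ is a disjoint union of families of connected curves, the preimage of $D$ is a union of sections, and there is a relative theta characteristic $\vartheta$. Let $\Jac\to U'$ be the relative Jacobian and $\mathcal P$ a Poincar\'e bundle which is trivial along the zero section.

As in the usual spectral correspondence \cite{Hi1,DM}, put
\[
\mathcal F=q_*(\mathcal P\otimes\vartheta),\qquad\Phi=\text{multiplication by }p\,dq .
\]
Let $x\in\Sigma_b$ be a point over $D$ with ramification index $e$. To a section vanishing to order $k$ at $x$ we assign the \emph{level} $(2k+1)/2e$. The fibers of $\mathcal F$ over $D$ are filtered by levels in $(0,1)$. The residue of $\Phi$ is multiplication by the function $f$ of section \ref{s5.2}. It vanishes at every such $x$, so it strictly raises the level. Thus $(\mathcal F,\Phi)$ is a family of strongly parabolic Higgs bundles over $\Jac$, with characteristic polynomial $a$.

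\begin{lemma}\label{liou}
On each fiber of $\Jac$, the form $\alpha_H$ is the invariant form given by the Serre pairing with $\SW$. The pull-back of $\alpha_H$ to the zero section vanishes.
\end{lemma}
\begin{proof}
A tangent vector $\xi\in H^1(\Sigma_b,\OO)$ has as Kodaira--Spencer class its image under the action of $q_*\OO$ on $\mathcal F$. The trace of $\xi\Phi$ is the push-forward of $\xi\SW\in H^1(\Sigma_b,K)$. This is the first claim.

Along the zero section $\mathcal F=q_*\vartheta$. By duality for the finite map $q$, the trace defines a nondegenerate symmetric pairing $\mathcal F\otimes\mathcal F\to K_{\P^1}$, for which $\Phi$ is self-adjoint. Let $z$ be a coordinate at $x$ in which the covering is $z\mapsto z^e$. The sections $z^k\sqrt{dz}$ and $z^{k'}\sqrt{dz}$ pair nontrivially in the fiber over $D$ exactly when $k+k'=e-1$, that is, when their levels add up to one. So the flags are self-dual. The Kodaira--Spencer classes along the zero section are therefore skew-adjoint, and their trace pairing with $\Phi$ is zero.
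\end{proof}

\begin{proof}[Proof of theorem \ref{main} (c)]
The correspondence $\Sigma\leftarrow Z\to X$ induces a homomorphism $\psi:\Jac\to X'$, which acts on $H^1$ as $\deg\varphi\cdot\iota$. It is surjective because $\iota$ is injective. By Poincar\'e's reducibility theorem, and after shrinking $U'$, there is a homomorphism $h:X'\to\Jac$ such that $\psi h$ is multiplication by a positive integer. Its kernel is finite.

By lemma \ref{liou} and (a), the restriction of $h^*\alpha_H$ to the fibers is $c\lambda$ for a constant $c\ne0$. So $h^*\alpha_H-c\alpha$ is a regular section of $\pi^*\Omega^1_{U'}$. The fibers are proper and connected, so this form is pulled back from $U'$. It vanishes on $\sigma$, by lemma \ref{liou} and the choice of $\sigma$. Hence $h^*\alpha_H=c\alpha$.
\end{proof}

\section{The Frobenius manifold}\label{s7}

Let $S$ be a polarization of $V$, and let $B_0\subset U$ be a germ of a hypersurface transversal to $\eps$. Put
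\[
F^3=\C\lambda,\qquad F^2=V^{1,0},\qquad F^1=(F^3)^{\perp_S},\qquad F^0=V\otimes\C .
\]
By \eqref{cy}, $\nabla F^3\subset F^2$, and $TB_0\to F^2/F^3$ is an isomorphism. For a section $\eta$ of $F^2$ we have $S(\nabla\eta,\lambda)=-S(\eta,\nabla\lambda)=0$, so $\nabla F^2\subset F^1$. Thus $F^\bullet$ is a variation of Hodge like filtrations of weight three with CY-condition in the sense of \cite{HHP}.

By \cite[Theorem 2.2]{HHP}, an opposite filtration and a generator of $F^3$ at the base point determine a Frobenius manifold of dimension $2r$. By \cite[\S\S4--5]{HHP}, its flat coordinates on $B_0$ and its potential are obtained from the periods of $\lambda$, and its multiplication from the cubic
\[
c(u,v,v')=S(\nabla_v\lambda,\nabla_u\nabla_{v'}\lambda).
\]
We can now express these data by curves, for every conical system. Part (b) below extends the residue formula of Balduzzi and Pantev \cite{Bal}, which is rederived in \cite[\S8]{HHP}.

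\begin{corollary}
Let $\Sigma\to U$ be as in theorem \ref{main}, with $U$ so small that the ramification points of $q$ are \'etale over $U$. Put $\eta_v=(\partial_vp)\,dq$.
\begin{itemize}
\item[(a)] The special coordinates and their adjoint coordinates, for any polarization, are periods of $p\,dq$ on $\Sigma_b$.
\item[(b)] If $S$ is the polarization induced by the intersection form of $\Sigma_b$, then
\[
c(u,v,v')=2\pi i\sum_x u\bigl(q(x)\bigr)\,\Res_x\frac{\eta_v\,\eta_{v'}}{dq},
\]
where $x$ runs over the ramification points of $q$ which do not lie over $D$.
\end{itemize}
\end{corollary}
\begin{proof}
Part (a) follows from theorem \ref{main} (a). For (b) we use Rauch's variational argument. The class $\nabla_u\eta_{v'}$ is represented by the meromorphic differential $\partial_u\eta_{v'}$. Near a ramification point $x$, choose a coordinate $z$ with $q=q(x)+z^e$, and write $\eta_{v'}=dG$. Then $\partial_u\eta_{v'}=d(\partial_uG)$, and
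\[
\partial_uG=-u(q(x))\,\frac{\eta_{v'}}{dq}+\text{a holomorphic function}.
\]
There are no other poles, and the points over $D$ do not contribute because their branch values are constant. Riemann's bilinear relation for differentials of the first and second kind gives $S(\eta_v,\partial_u\eta_{v'})=-2\pi i\sum_x\Res_x(\eta_v\,\partial_uG)$, which is the formula.
\end{proof}

If the very general fiber of $\pi$ has Picard number one, all polarizations of $V$ are proportional, and (b) holds for each of them up to a constant factor.

\end{document}
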